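\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\T}{\mathsf{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\jb}[1]{\langle #1\rangle}
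\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Large solutions to cubic Klein-Gordon systems]
{Long range scattering for large solutions to defocusing cubic
Klein-Gordon systems in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of arbitrary size to the $N$-component system
$(\square+1)u+\nabla V(u)=0$ on the line, where $V$ is any positive quartic
form and the data have finite energy and compact support. Every solution decays
in $L^4$ on hyperboloids at the free rate, follows the limit ODE system on
bounded intervals of logarithmic time, and selects a limiting level set of that
system on almost every ray. On almost every ray where this level set has small
Lyapunov exponent, the solution converges to an exact orbit of the ODE. This
gives large data asymptotic completeness for the complex cubic equation, for the
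$O(N)$ model, and for a nonempty open set of two-component potentials. For the
other two-component potentials, only rays which end on a separatrix can be
exceptional.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the behavior as $t\to\infty$ of solutions, not assumed small, to
\begin{equation}\label{E:sys}
(\square+1)u=-\nabla V(u),\qquad (u,\pt_tu)|_{t=0}=(u_0,u_1),
\end{equation}
where $u:\R\times\R\to\R^N$, $\square=\pt_t^2-\pt_x^2$, and $V$ is a homogeneous
polynomial of degree four. A cubic term is of long range type on the line. One
expects the amplitude of $u$ along each ray to obey an ODE in the variable
$\log t$, called the \emph{limit ODE system}.

For small data this has been confirmed in many cases. For
\[
(\square+1)u=\pm u^3,\qquad u\in\R,
\]
Delort \cite{Del} found a logarithmic phase correction; see also \cite{LS1,HN}.
For the complex equation
\begin{equation}\label{E:complex}
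(\square+1)u=\pm|u|^2u,\qquad u\in\C\simeq\R^2,
\end{equation}
decay is due to Sunagawa \cite{Su} and the asymptotic profile to Segata
\cite{Se}. Masaki, Segata and Uriya \cite{MSU} proposed to classify two-component
cubic systems by their large time behavior. Guided by the limit ODE system, they
classified two degenerate families and found new types of behavior. See
\cite{KS} for dissipative systems and \cite{Ma} for later progress on the
Schr\"odinger analogue.

In these works smallness is what justifies the ODE. The error is controlled by
derivatives which grow like $t^{C\eps^2}$ for data of size $\eps$, and the
argument stops when $C\eps^2$ is not small. For large data, scattering is known
for short range defocusing powers such as $p>5$ \cite{Na}. In the long range case
one can construct solutions with large prescribed final states; see \cite{LS2}
for the scalar Klein-Gordon equation and \cite{KM,SW} for Schr\"odinger
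equations. The converse problem, to describe \emph{every} solution, was solved
by Deift and Zhou \cite{DZ} for the defocusing cubic Schr\"odinger equation by
means of its complete integrability; see also \cite{GO}. The system
\eqref{E:sys} has no such structure, and for general $V$ even its limit ODE
system has no explicit solution.

We show that the limit ODE system nevertheless governs all localized solutions
of all defocusing systems \eqref{E:sys}. Some sign condition is necessary, since
large solutions to $(\square+1)u=u^3$ can blow up.

\begin{assumption}\label{A}
$V(u)>0$ for $u\ne0$. The data $(u_0,u_1)\in H^1\times L^2$ are supported in
$[-B,B]$, where $B\ge1$.
\end{assumption}

This is assumed throughout. The solution is then global.

\subsection{The limit ODE system}
Write $V(u)=\frac14\T(u,u,u,u)$ with $\T$ symmetric and multilinear, and extend
$\T$ to $\C^N$ multilinearly. With three arguments, $\T$ denotes a vector, so
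that $F(u):=\nabla V(u)=\T(u,u,u)$. As in \cite{Del,MSU}, put
\[
t+2B=\tau\cosh z,\qquad x=\tau\sinh z,\qquad s=\log\tau,\qquad \tau\ge2B .
\]
A line $z=\text{const}$ is called a \emph{ray}. With $w=\tau^{1/2}u$, define
\begin{equation}\label{E:alpha}
\alpha(s,z)=\tfrac12e^{-i\tau}(w-i\pt_\tau w),\qquad\text{so that}\qquad
u=2\tau^{-1/2}\Re(e^{i\tau}\alpha).
\end{equation}
The limit ODE system is
\begin{equation}\label{E:ODE}
\frac{dA}{ds}=i\cF(A),\qquad \cF(A)=\tfrac32\T(A,A,\bar A),\qquad A\in\C^N .
\end{equation}
Its flow $\Phi_s$ is Hamiltonian and conserves
\[
\cI(a)=(|a|^2,H(a)),\qquad H(a)=\T(a,a,\bar a,\bar a).
\]

\subsection{Results for a general potential}

\begin{theorem}[Decay]\label{T:decay}
There is a constant $C$, depending on the solution, such that for $\tau\ge2B$
\[
\int_\R\big(|u|^4+|\tau^{-1}\pt_zu|^2\big)\,\tau\,dz\le C\tau^{-1},
\qquad \sup_z|u|\le C\tau^{-1/3}.
\]
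\end{theorem}

The first rate is that of free solutions. It shows that the energy on the
hyperboloid $\tau=\text{const}$ equals $2\|\alpha\|_{L^2_z}^2+O(\tau^{-1})$.
Thus $L^2_z$ asymptotics for $\alpha$ are asymptotics for $u$ in the energy norm
on hyperboloids.

\begin{theorem}[Validity of the limit ODE system]\label{T:ODE}\
\begin{enumerate}
\item For every $S>0$,
$\displaystyle\lim_{s\to\infty}\sup_{0\le\sigma\le S}
\|\alpha(s+\sigma)-\Phi_\sigma(\alpha(s))\|_{L^2(\R)}=0$.
\item As $s\to\infty$, $\cI(\alpha(s,\cdot))$ converges in measure to a function
$\cI_+:\R\to\cI(\C^N)$. The first component converges in $L^1(\R)$.
\end{enumerate}
\end{theorem}

For $\iota\in\cI(\C^N)$, the Lyapunov exponent of the level set is
\[
\lambda(\iota)=\lim_{s\to\infty}\frac1s\log\max_{\cI(a)=\iota}\|d\Phi_s(a)\| .
\]
The limit exists by subadditivity. Our main result identifies a single orbit of
\eqref{E:ODE} which the solution follows for all large times.

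\begin{theorem}[Long range scattering]\label{T:main}
Let $\cZ=\{z\in\R\ |\ \lambda(\cI_+(z))<1/200\}$. There is a unique
$a\in L^2(\cZ;\C^N)$ such that, for almost every $z\in\cZ$,
$\cI(a(z))=\cI_+(z)$ and
\begin{equation}\label{E:ray}
\int_{\log 2B}^\infty e^{s/100}\,|\alpha(s,z)-\Phi_s(a(z))|^2\,ds<\infty .
\end{equation}
Moreover, $\|\alpha(s)-\Phi_s(a)\|_{L^2(\cZ)}\to0$ as $s\to\infty$.
\end{theorem}

\subsection{Asymptotic completeness for specific systems}
If $\lambda\equiv0$, then $\cZ=\R$ for every solution, and we call the system
\emph{asymptotically complete}. This condition involves only the ODE.

\begin{corollary}[The $O(N)$ model]\label{C:ON}
The system $(\square+1)u+|u|^2u=0$ is asymptotically complete for every $N$. For
each solution there is $a\in L^2(\R;\C^N)$ such that
\[
u=\frac{2}{\tau^{1/2}}\Re\Big[e^{i\tau}
\exp\Big(\tfrac i2\big(3|a|^2+\bar a\,{}^ta-a\,{}^t\bar a\big)\log\tau\Big)a\Big]+o(1)
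\quad\text{in }L^2(\tau\,dz)
\]
as $\tau\to\infty$. The case $N=2$ is the defocusing equation \eqref{E:complex}.
\end{corollary}

When $N=2$, the function $H(a)/|a|^4$ is defined on the sphere $\C P^1$. By a
\emph{saddle value} we mean its value at a critical point where the Hessian has
negative determinant. There are finitely many such values.

\begin{corollary}[Two components]\label{C:two}
Let $N=2$ and write $\cI_+=(\rho_+,h_+)$. Then $z\in\cZ$ unless $\rho_+(z)>0$ and
$h_+(z)/\rho_+(z)^2$ is a saddle value. A system without saddle values is
asymptotically complete. This includes all $V$ in a neighborhood of
$\frac14(u_1^2+\kappa u_2^2)^2$, for each $0<\kappa<1/3$.
\end{corollary}

\begin{remark}
Since $\lambda(\rho,h)\le C\rho$, the set $\R\setminus\cZ$ always has finite
measure. We do not know whether its measure can be positive. On this set we
prove only Theorems \ref{T:decay} and \ref{T:ODE}. The number $1/200$ is not
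optimized, and we do not claim the uniform decay rate $\tau^{-1/2}$.
\end{remark}

\subsection{A summary of the method}
For the Schr\"odinger equation, the analogue of Theorem \ref{T:decay} follows
from the pseudo-conformal law \cite{GV}. The system \eqref{E:sys} has no such
law, and no positive conserved charge. We construct an explicit substitute which
holds up to a sextic error. If the substitute has size $\eps$, an interaction
Morawetz estimate bounds sextic space-time integrals only by $\eps^{1/2}$, which
is too large. However, the same estimate shows that $u$ is locally close to a
plane wave, and the error cancels on plane waves. This improves $\eps^{1/2}$ to
$\eps^{7/6}$.

Interaction functionals built on the stress tensor are well known; see
\cite{PV,Ser}. The idea of combining them with quartic corrections to
conservation laws is due to Ifrim and Tataru \cite{IT}, who treat small data.
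Here the determinant of the stress tensor has no sign, and we recover positivity
by averaging the tensor first.

Theorem \ref{T:decay} does not bound $\alpha$ pointwise, and the dispersive error
in \eqref{E:ODE} is not known to be integrable in $s$. To prove Theorem
\ref{T:main}, we discard at each time scale the rays on which $\alpha$ oscillates
too much, and we propagate a H\"older-type $L^2$ bound on the other rays. The
discarded sets have small total measure. This bookkeeping is in the spirit of
multiscale analysis \cite{FS}. The high frequency normal form in Lemma
\ref{L:linear} is related to the modified energies of \cite{KM,SW}.

\smallskip
Section \ref{S:pre} introduces the modified energy, and Section \ref{S:sextic}
estimates its error. Theorems \ref{T:decay}, \ref{T:ODE} and \ref{T:main} are
proved in Sections \ref{S:decay}, \ref{S:ODE} and \ref{S:main}, and the
corollaries in Section \ref{S:cor}. Implicit constants may depend on $V$ and on
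the solution. Differential identities for $u$ are understood in integrated form;
they follow by approximation with smooth data.

\section{Preliminaries}\label{S:pre}

\subsection{A first order system}
Put $D=\tau^{-1}\pt_z$, $X=\tau z$ and $dX=\tau\,dz$. In Sections
\ref{S:pre}--\ref{S:decay}, norms and inner products refer to $dX$. By finite
propagation speed, $u$ is supported in $|z|\le\log\tau$. Conservation of energy
gives
\begin{equation}\label{E:flux}
\int\Big\{\frac{e^{-z}}4|\pt_\tau u+Du|^2+\frac{e^{z}}4|\pt_\tau u-Du|^2
+\cosh z\Big(\frac{|u|^2}2+V\Big)\Big\}dX\lesssim1 .
\end{equation}
With the notation $\dot g=(\pt_\tau+\frac1{2\tau})g$, the equation is
\[
\ddot u=D^2u-u-F-\tfrac1{4\tau^2}u .
\]
The quantity
$\int\{\frac12(|\dot u|^2+|Du|^2+(1+\frac1{4\tau^2})|u|^2)+V\}dX$ has derivative
$-\tau^{-1}\int(|Du|^2+V+\frac1{4\tau^2}|u|^2)dX$. Hence it is bounded, and
\begin{equation}\label{E:weak}
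\int^\infty\|Du\|_2^2\,\frac{d\tau}\tau<\infty .
\end{equation}

Let $G=(1-D^2)^{-1}$, which is convolution in $X$ with $\frac12e^{-|X|}$. Define
\[
\phi=-G\dot u,\qquad\psi=D\phi,\qquad Y=(u,\phi,\psi),\qquad
\cN=\|DY\|_2^2+\|Y\|_4^4 .
\]
Then
\begin{equation}\label{E:basic}
\|Y\|_2+\|DY\|_2\lesssim1,\qquad
\|Y\|_\infty^3\lesssim\|Y\|_4^2\|DY\|_2\le\cN .
\end{equation}
Since $[\pt_\tau,D]=-D/\tau$ and $[\pt_\tau,G]=-2D^2G^2/\tau$, we have
\begin{equation}\label{E:Y}
\dot u=D\psi-\phi,\qquad
\dot\phi=u+GF+\frac{r_1}\tau,\qquad
\dot\psi=Du+DGF+\frac{r_2}\tau,
\end{equation}
where $r_1=\frac1{4\tau}Gu-2DG\psi$ and $r_2=Dr_1-\psi$. In particular,
\[
\frac d{d\tau}\jb{\psi,Du}=-\|\psi\|_2^2-\|D\psi\|_2^2+O(\|Du\|_2^2+\tau^{-1}).
\]
Divide by $\tau$, integrate, and use \eqref{E:weak}. This gives
$\int^\infty\|DY\|_2^2\,d\tau/\tau<\infty$. As
$\|Y\|_4^4\lesssim\|Y\|_2^3\|DY\|_2$, we conclude that
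\begin{equation}\label{E:liminf}
\liminf_{\tau\to\infty}\cN(\tau)=0 .
\end{equation}

\subsection{The modified energy}
Here a monomial such as $u^2\phi^2$ stands for $\T(u,u,\phi,\phi)$. Let
\begin{align*}
q(Y)&=\tfrac3{16}(u^4+2u^2\phi^2+\phi^4)+\tfrac38(\phi^2\psi^2-u^2\psi^2)
-\tfrac1{16}\psi^4,\\
\cE&=\tfrac12\|DY\|_2^2+\int q\,dX+\tfrac1{2\tau}\jb{(1-G)\psi,Du},\\
\cD&=\tfrac12\big(\|\psi\|_2^2+\|G^{1/2}Du\|_2^2\big),\\
\cS(Y)&=\int\sigma(Y)\,dX,\qquad \sigma(Y)=q_\phi\cdot GF+q_\psi\cdot DGF .
\end{align*}
Subscripts on $q$ denote gradients. Since
$q(u,\phi,0)=\frac1\pi\int_0^{2\pi}V(u\cos\theta+\phi\sin\theta)d\theta$, we have
$q\ge c|Y|^4-C|Y|^2|\psi|^2$. Hence
\begin{equation}\label{E:coercive}
\cE\sim\cN\qquad\text{if $\cN$ is small and $\tau$ is large.}
\end{equation}

\begin{lemma}\label{L:energy}
$\frac d{d\tau}(\tau\cE)=-\cD+\tau\cS(Y)+O(\cN^{5/3}+\cN/\tau)$.
\end{lemma}

\begin{proof}
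Using $\|DY\|_2^2=\|Du\|_2^2+\jb{(1-G)\dot u,\dot u}$ and $(1-G)\dot u=D\psi$,
we find
\[
\frac d{d\tau}\frac12\|DY\|_2^2
=-\frac1\tau(\|Du\|_2^2+\|\psi\|_2^2)-\jb{D\psi,F}+O(\cN/\tau^2).
\]
The polynomial $q$ satisfies, by direct expansion with $D\phi=\psi$,
\[
q_u\cdot(D\psi-\phi)+q_\phi\cdot u+q_\psi\cdot Du
=u^3D\psi+\tfrac14D\big(3u\phi^2\psi-u\psi^3-u^3\psi\big).
\]
Therefore \eqref{E:Y} gives
\[
\frac d{d\tau}\int q\,dX=-\frac1\tau\int q\,dX+\jb{D\psi,F}+\cS(Y)
+\frac1\tau\int(q_\phi\cdot r_1+q_\psi\cdot r_2)\,dX .
\]
The last integral is $O(\cN^{5/3}+\cN/\tau)$. To see this, move $D$ onto
$q_\phi$ in the term $q_\phi\cdot DG\psi$, and use
$|q_\psi|\lesssim|Y|^2|\psi|$, $\|r_2\|_2\lesssim\|DY\|_2$ and \eqref{E:basic}.
Finally,
\[
\frac d{d\tau}\jb{(1-G)\psi,Du}
=\|Du\|_2^2-\|G^{1/2}Du\|_2^2-\|D\psi\|_2^2+O(\cN^{5/3}+\cN/\tau).
\]
Combining the three derivatives proves the lemma.
\end{proof}

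\section{Estimate of the sextic term}\label{S:sextic}

\begin{proposition}\label{P:sextic}
Let $2B\le T\le T'\le2T$, and suppose that $\cN\le\eps\le1$ on $[T,T']$. Then
\[
\Big|\int_T^{T'}\cS(Y)\,d\tau\Big|\lesssim\eps^{7/6}.
\]
\end{proposition}

Since $|\cS|\lesssim\|Y\|_6^6\lesssim\eps^{5/3}$, we may assume $T'\ge T+1$. In
this section only, $t$ and $x$ denote the conformal coordinates
$t=T\log(\tau/T)\in[0,t_1]$ and $x=Tz$. Note that $1/2\le t_1\le T$. Put
$\mu=\tau/T=e^{t/T}\in[1,2]$. Then $\pt_t=\mu\pt_\tau$, $\pt_x=\mu D$, and
\begin{equation}\label{E:conf}
\square u+\mu^2(u+F)=0,\qquad \square=\pt_+\pt_-,\qquad\pt_\pm=\pt_t\pm\pt_x .
\end{equation}
We extend $\mu$ continuously by constants outside $[0,t_1]$.

\subsection{An interaction Morawetz estimate}
Fix an even function $\varphi_0\sim\jb{\cdot}^{-4}$ with integral one, compactly
supported Fourier transform, and $|\varphi_0'|+|\varphi_0''|\lesssim\varphi_0$.
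One can take a multiple of $\jb{\cdot}^{-4}*k^2$, with $k$ a real even
band-limited Schwartz function. Let $L$ be a large absolute constant, and put
\[
\varphi_1=L^{-1}\varphi_0(\cdot/L),\qquad
\varphi(t,x)=\varphi_1(t)\varphi_1(x),\qquad
[g]=\varphi*(1_{0\le t\le t_1}\,g).
\]
In this section an explicit constant $C$ is independent of $L$. The symbol
$\err$ stands for any function on $\R^2$ with $\iint|\err|\lesssim1$.

Let $e=|\pt_tu|^2+|\pt_xu|^2+|u|^2$. By \eqref{E:basic}, $\int e\,dx\lesssim1$ and
\begin{equation}\label{E:esmall}
[e]\lesssim\eps^{2/3}\quad\text{on }\R^2 .
\end{equation}
Two kinds of terms are of type $\err$: the function $T^{-1}[e]$, and the boundary
terms $\pt_t[g]-[\pt_tg]$ when $\int|g|\,dx\lesssim1$. Define
\begin{gather*}
A_\pm=[|\pt_\pm u|^2],\quad Q=[\pt_+u\cdot\pt_-u],\quad
U=[\mu^2(|u|^2+2V)],\quad \mathsf V=[\mu^2V],\\
\Gamma=A_+A_--Q^2\ge0,\qquad\Pi=Q-U .
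\end{gather*}

\begin{lemma}\label{L:Mor}
$\iint_{\R^2}(\Gamma+\Pi^2+U\mathsf V)\,dx\,dt\lesssim\eps^{1/2}$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Multiplying \eqref{E:conf} by $\pt_\pm u$ and averaging, we get
\begin{equation}\label{E:cons}
\pt_-A_++\pt_+U=\err,\qquad\pt_+A_-+\pt_-U=\err .
\end{equation}
Put $E_\pm=\frac12(A_++A_-)\pm U$ and $p=\frac12(A_--A_+)=-2[\pt_tu\cdot\pt_xu]$.
Then $\pt_tE_++\pt_xp=\err$. Momentum is exactly conserved for \eqref{E:conf},
so $\pt_tp+\pt_xE_-$ consists of boundary terms only. Since
$\|\pt_tu\cdot\pt_xu\|_{L^1_x}\lesssim\eps^{1/2}$, both the $L^1(\R^2)$ norm of
these terms and $\|p\|_{L^\infty_tL^1_x}$ are $O(\eps^{1/2})$. The functional
$\iint_{x<x'}E_+(t,x)p(t,x')\,dx\,dx'$ vanishes at $t=\pm\infty$. Integrating its
derivative gives $|\iint(E_+E_--p^2)|\lesssim\eps^{1/2}$. As
$E_+E_--p^2=A_+A_--U^2$, this yields
\begin{equation}\label{E:det}
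\iint(\Gamma+\Pi^2+2U\Pi)\lesssim\eps^{1/2}.
\end{equation}

\emph{Step 2.} By \eqref{E:conf} and $u\cdot F=4V$,
\[
\Pi=2\mathsf V+\tfrac12[\square|u|^2]
=2\mathsf V+\tfrac12\mu^{-2}\square(U-2\mathsf V)+\err .
\]
Here we commuted $\mu^2$ with convolution by $\square\varphi$, using
$|\mu(t)-\mu(t')|\lesssim|t-t'|/T$. Since
$|\square\mathsf V|\le CL^{-2}\mathsf V$, an integration by parts and
\eqref{E:esmall} give
\begin{equation}\label{E:UPi}
\iint2U\Pi\ge3\iint U\mathsf V-\iint\mu^{-2}\pt_+U\,\pt_-U-O(\eps^{2/3}).
\end{equation}

\emph{Step 3.} We claim the pointwise upper bound
\begin{equation}\label{E:timelike}
\pt_+U\,\pt_-U\le C|\nabla\Pi|^2+CL^{-2}(\Gamma+\Pi^2)+[e]\,|\err| .
\end{equation}
If $Q\le\sqrt\Gamma$, then $U\le\sqrt\Gamma+|\Pi|$, and the claim follows from
$|\nabla U|\le CL^{-1}U$. Consider a point where $Q>\sqrt\Gamma$. By symmetry
assume $A_+\ge A_-$ there, so that $A_-\le\sqrt2\,Q$. Freeze the number
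$\theta=Q/A_+\in(0,1]$ and let $g=\pt_-u-\theta\pt_+u$. At this point
$[|g|^2]=\Gamma/A_+$. Since $A_--\theta Q=[\pt_-u\cdot g]$, we get
\[
|\pt_+A_--\theta\pt_+Q|\le CL^{-1}(A_-\Gamma/A_+)^{1/2}\le CL^{-1}(\theta\Gamma)^{1/2}.
\]
Thus $\pt_+A_-=\theta\pt_+U+k$ with
$|k|\le\theta|\pt_+\Pi|+CL^{-1}(\theta\Gamma)^{1/2}$. It follows that
$-\pt_+U\,\pt_+A_-\le k^2/(4\theta)$. Together with \eqref{E:cons}, this proves
\eqref{E:timelike}.

The spectrum of $\Pi$ lies in a ball of radius $C/L$, so
$\iint|\nabla\Pi|^2\le CL^{-2}\iint\Pi^2$. For large $L$, the lemma follows from
\eqref{E:det}--\eqref{E:timelike}.
\end{proof}

\subsection{Local quantities}
At a point $(t,x)$ with $0\le t\le t_1$, write
\[
\|g\|_*^2=\int\varphi_1(x-x')|g(t,x')|^2dx' .
\]
For a unit vector $c=(c_1,c_2)\in\R^2$ put $Z=c_1\psi+c_2u$ and
$W=c_1Du+c_2\dot u$. Define the functions
\begin{gather*}
m=\|Y\|_*,\qquad d=\|DY\|_*,\qquad M=(m^2+d^2)^{1/2},\\
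\omega^2=\min_{|c|=1}\big(\|Z\|_*^2+\|DZ\|_*^2+\|W\|_*^2\big).
\end{gather*}

\begin{lemma}\label{L:local}
$\int_T^{T'}\!\int(m^6+M^2\omega^2)\,dX\,d\tau\lesssim\eps^{1/2}$.
\end{lemma}

\begin{proof}
The operators $G$, $DG$, $D^2G$ are bounded for $\|\cdot\|_*$, and
$\|u\|_\infty\lesssim1$. Weighted energy estimates for \eqref{E:Y} and its
derivative therefore show that $m$ and $M$ change at most by a constant factor
in unit time. Hence
\begin{equation}\label{E:fixed}
m^2\lesssim[|Y|^2],\qquad M^2\lesssim[|Y|^2+|DY|^2]\lesssim[e].
\end{equation}

Suppose that $\pt_\tau g=g^*+k_1$ and $\pt_\tau g^*=D^2g-g+k_2+Dk_3$. Then
\begin{multline*}
\pt_t(g\cdot g^*)-\pt_x\big(g\cdot(Dg+k_3)\big)\\
=\mu\big(|g^*|^2-|g|^2-|Dg|^2+k_1\cdot g^*+k_2\cdot g-k_3\cdot Dg\big).
\end{multline*}
After averaging, the derivatives on the left fall on $\varphi$ and give a factor
$CL^{-1}$, apart from boundary terms. If $\|g\|_2+\|g^*\|_2\lesssim1$, we obtain
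\begin{equation}\label{E:equi}
[|g|^2+|Dg|^2]\lesssim[|g^*|^2]+\textstyle\sum_j[|k_j|^2]+|\err| .
\end{equation}

For $(g,g^*)=(\phi,u)$ this gives $[|Y|^2]\lesssim U+|\err|$. Also
$U^2\lesssim\mathsf V$, by the Cauchy-Schwarz inequality and the positivity of
$V$. Thus $m^6\lesssim U\mathsf V+\eps^{4/3}|\err|$, and Lemma \ref{L:Mor} bounds
$\iint m^6$. Next, $(G|F|)^2\lesssim m^2\,GV$, and $[|Y|^2]$ changes at most by a
polynomial factor under translations. Therefore
\begin{equation}\label{E:GF}
\iint_{0\le t\le t_1}(G|F|)^2\lesssim\iint[|Y|^2]\,\mathsf V\lesssim\eps^{1/2}.
\end{equation}

Up to terms which are $O(\tau^{-1})$ in $L^2$, \eqref{E:Y} gives
\[
\pt_\tau Z=W+c_1DGF,\qquad\pt_\tau W=D^2Z-Z-c_2GF+D(c_2DGF).
\]
So \eqref{E:equi} applies to $(Z,W)$, with a majorant $\err$ independent of $c$.
Let $\gamma$ be the smaller eigenvalue of the Gram matrix
$\left(\begin{smallmatrix}A_+&Q\\Q&A_-\end{smallmatrix}\right)$. At each point we
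can choose $c$ with $[|W|^2]\lesssim\gamma+T^{-2}[e]$. Since
$[e]\lesssim A_++A_-+|\Pi|$ and $\gamma\le\sqrt\Gamma$, we have
$[e]\gamma\lesssim\Gamma+\Pi^2$. Using \eqref{E:esmall} and \eqref{E:fixed}, we
find, with $t'$ restricted to $[0,t_1]$,
\[
\int_{|t'-t|\le1}(M^2\omega^2)(t',x)\,dt'
\lesssim\Big(\Gamma+\Pi^2+\eps^{2/3}\big([(G|F|)^2]+|\err|\big)\Big)(t,x).
\]
Integrate, and use Lemma \ref{L:Mor} and \eqref{E:GF}.
\end{proof}

\subsection{Approximation by plane waves}
A \emph{plane wave} is a triple
\[
Y_0(X)=\Re\Big[\Big(i,\frac1{\jb\xi},\frac{i\xi}{\jb\xi}\Big)b\,e^{i\xi X}\Big],
\qquad\xi\in\R,\quad b\in\C^N .
\]
We may assume $Y\not\equiv0$, so that $m>0$. Put
\[
\delta=M^2\omega/m^2,\qquad d_0=\min(d,m).
\]

\begin{lemma}\label{L:plane}
Fix a time and a point, translated to $X=0$. There is a plane wave such that
\[
|b|\lesssim m,\qquad\min(|\xi|,1)|b|\lesssim d_0+\delta,\qquad
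|Y(X)-Y_0(X)|\lesssim\delta\jb X^3 .
\]
\end{lemma}

\begin{proof}
Let $c_0$ be a small constant. If $M\omega\ge c_0m^2$, then $\delta\gtrsim M$,
and $b=0$ works by the Sobolev inequality. Assume $M\omega<c_0m^2$. Take a
minimizing $c$ with $c_1\ge0$, and put $\kappa=c_1^2-c_2^2$. Linear combinations
of $DZ$ and $W$ give
\begin{equation}\label{E:elim}
\|\kappa D\psi+c_2^2\phi\|_*+\|\kappa Du-c_1c_2\phi\|_*\lesssim\omega .
\end{equation}
We claim that
\begin{equation}\label{E:kappa}
\kappa\gtrsim m^2/M^2,\qquad\|\phi\|_*\lesssim\sqrt\kappa\,m .
\end{equation}
This is clear if $\kappa\ge1/2$. Otherwise $c_2^2\ge1/4$. Pairing the first
expression in \eqref{E:elim} with $\phi$, we get
\[
\tfrac14\|\phi\|_*^2\le\kappa\|\psi\|_*^2+CL^{-1}|\kappa|\|\phi\|_*\|\psi\|_*
+C\omega\|\phi\|_* .
\]
Hence $\|\phi\|_*\lesssim\sqrt{\kappa_+}\,m+\omega$, where
$\kappa_+=\max(\kappa,0)$. Also $\|u\|_*\lesssim\|\psi\|_*+\omega$ and
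$\|\psi\|_*^2\lesssim\|\phi\|_*M$. Thus
$m^2\lesssim\sqrt{\kappa_+}\,mM+M\omega$, and \eqref{E:kappa} follows.

Let $\xi=-c_2/\sqrt\kappa$, so that $\jb\xi=c_1/\sqrt\kappa$. The function
$\psi-\xi\jb\xi^{-1}u=Z/c_1$ and its derivative have norm $O(\omega)$. By
\eqref{E:elim} and \eqref{E:kappa}, $g=\jb\xi\phi-iu$ satisfies
\[
\|g\|_*\lesssim m,\qquad\|Dg-i\xi g\|_*\lesssim\omega/\kappa\lesssim\delta .
\]
In particular $|\xi|\|g\|_*\lesssim\jb\xi d+\delta$. Choose $X_0\in[0,1]$ with
$|g(X_0)|\lesssim\|g\|_*$, and put $b=e^{-i\xi X_0}g(X_0)$. Integration gives
$|g-be^{i\xi X}|\lesssim\delta\jb X^3$, and the lemma follows.
\end{proof}

\begin{lemma}\label{L:null}
For a plane wave, $\sigma(Y_0)=\sum_{0<|j|\le3}\sigma_je^{2ij\xi X}$, where
$\sigma_j$ has bidegree $(3+j,3-j)$ in $(b,\bar b)$. That is, the term of
bidegree $(3,3)$ vanishes.
\end{lemma}

\begin{proof}
Each of $q_\phi$, $q_\psi$, $GF$, $DGF$ has the form
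\[
\Re\big(k_1\T(b,b,\bar b)e^{i\xi X}+k_3\T(b,b,b)e^{3i\xi X}\big)
\]
with scalars $k_1,k_3$. Each factor $u$, $\psi$ or $D$ contributes one factor
$i$. So $k_1,k_3$ are real for $q_\phi$ and $DGF$, and imaginary for $q_\psi$ and
$GF$. Hence neither $q_\phi\cdot GF$ nor $q_\psi\cdot DGF$ has a term of bidegree
$(3,3)$.
\end{proof}

\subsection{Proof of Proposition \ref{P:sextic}}
Let $\chi$ be a smooth, real, even Fourier multiplier in $X$, equal to one on
$[-\frac12,\frac12]$ and supported in $[-1,1]$. The function
$\zeta=G^{-1/2}\phi-iu$ satisfies $\dot\zeta=iG^{-1/2}\zeta+G^{1/2}F$, up to
$\tau^{-1}$ times linear terms. Expand $\cS(\chi Y)$ in $\zeta$ and $\bar\zeta$,
and write
\[
\cS(Y)=\cS_{\rm nr}+\cS_{\rm r}+\cS_{\rm h},\qquad
\cS_{\rm h}=\cS(Y)-\cS(\chi Y),
\]
where $\cS_{\rm r}$ is the part of $\cS(\chi Y)$ of bidegree $(3,3)$. The
densities of $\cS_{\rm nr}$ and $\cS_{\rm r}$ have symbols in $C_c^\infty(\R^6)$.
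Such a density has a Schwartz kernel, so it is bounded by the product of
polynomially weighted local $L^2$ norms of its six arguments.

\emph{The non-resonant part.} Here the phase $\sum_j\pm\jb{\xi_j}$ has at least
four equal signs. Its modulus is at least $4-2\sqrt2$ when all $|\xi_j|\le1$.
Dividing each symbol by $i$ times its phase gives a form $\mathcal R$ with
$|\mathcal R|\lesssim\|Y\|_6^6\lesssim\eps^{5/3}$. Since
$|F|\lesssim\eps^{2/3}|u|$,
\[
\Big|\frac{d\mathcal R}{d\tau}-\cS_{\rm nr}\Big|
\lesssim\eps^{2/3}\int m^6dX+\frac{\eps^{5/3}}\tau .
\]
The last term includes the dependence of $D$ and $dX$ on $\tau$. By Lemma
\ref{L:local}, $|\int\cS_{\rm nr}\,d\tau|\lesssim\eps^{7/6}$.

For the other two parts we prove, at each time,
\begin{equation}\label{E:rh}
|\cS_{\rm r}|+|\cS_{\rm h}|\lesssim\int m^4\delta\,(d_0+\delta)\,dX .
\end{equation}
In both cases we choose a suitable density and estimate it at one point, where we
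write $Y=Y_0+Y_1$ by Lemma \ref{L:plane}.

\emph{The resonant part.} Symmetrize the tensor-valued symbol $\mathsf m$ of
$\cS_{\rm r}$ in the three factors $\zeta$ and in the three factors $\bar\zeta$.
It is an even function, because each term of $\sigma$ contains an even number of
factors $\psi$ or $D$. By Lemma \ref{L:null} with $\xi=0$, $\mathsf m(0)=0$. So
Taylor's formula gives $\mathsf m=\sum\xi_j\xi_k\mathsf m_{jk}$ with
$\mathsf m_{jk}\in C_c^\infty$. Using $\sum\xi_j=0$, we can keep only terms with
$j\ne k$. This changes neither the integral nor the value of the density on plane
waves, which is zero by Lemma \ref{L:null}.

Now replace $Y$ by $Y_0$ one factor at a time. Each difference contains one
factor $Y_1$, which contributes $\delta$. At least one of the other factors is
differentiated and contributes $d_0+\delta$. The remaining four contribute $m^4$.

\emph{The high frequency part.} Take a Schwartz function $k$ with integral one
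and spectrum in $(-\frac1{20},\frac1{20})$. We use the density
$\Sigma(Y)=k*(\sigma(Y)-\sigma(\chi Y))$. By Lemma \ref{L:null},
\[
\Sigma(Y_0)=(1-\chi(\xi)^6)\,k*\sigma(Y_0)=0 .
\]
The value of $\Sigma$ at the origin is a finite sum of terms
$\iint K(X,X')B_1(X)B_2(X')$, where $K$ is bounded and rapidly decreasing and
$B_1,B_2$ are cubic in $Y$ or $\chi Y$. On unit intervals, up to polynomial
weights, $Y_1$ and $\chi Y_1$ are $O(\min(m,\delta))$ in $L^2$ and $O(\delta)$ in
$L^\infty$. Estimate each $B_i$ in $L^1$ by $L^2\times L^2\times L^\infty$. Then
all terms with at least two factors $Y_1$ are $O(m^4\delta^2)$.

The term linear in $Y_1$ is $O(|b|^5\delta)$. If $|\xi|\ge1/20$, then
$|b|\lesssim d_0+\delta$ and this bound suffices. If $|\xi|<1/20$, the term equals
$k*\big(d\sigma(Y_0)(1-\chi)Y_1\big)$. It vanishes, since the spectrum of the
bracket lies outside $(-\frac14,\frac14)$. This proves \eqref{E:rh}.

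\emph{Conclusion.} Since $Md_0\lesssim md$, the integrand in \eqref{E:rh} is
$O(M^4\omega^2+m^3d\,M\omega)$. We have $M^2\lesssim\eps^{2/3}$ and
$\int d^2dX\lesssim\eps$. So Lemma \ref{L:local} gives
\begin{equation}\label{E:almost}
\int_T^{T'}(|\cS_{\rm r}|+|\cS_{\rm h}|)\,d\tau
\lesssim\eps^{7/6}+\eps^{3/4}\Big(\int_T^{T'}\sup_Xm^6\,d\tau\Big)^{1/2}.
\end{equation}
Let $n=\sech*(|Y|^2-\frac12D^2|\phi|^2)$. As $|\sech''|\le\sech$, we have
$\frac12\sech*|Y|^2\le n\lesssim m^2$, and hence $\sup m^2\lesssim\sup n$. On a
plane wave, $|Y|^2-\frac12D^2|\phi|^2=|b|^2$ is constant. So Lemma \ref{L:plane}
gives $|Dn|\lesssim m\delta$, and
\[
\int_T^{T'}\sup_Xm^6\,d\tau\lesssim\iint n^2|Dn|\lesssim\iint m^3M^2\omega
\lesssim\eps^{1/3}\eps^{1/2}.
\]
Since $\frac34+\frac5{12}=\frac76$, the proposition follows from
\eqref{E:almost}.\qed

\section{Proof of Theorem \ref{T:decay}}\label{S:decay}

In view of \eqref{E:basic}, the theorem is contained in the next statement.

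\begin{proposition}\label{P:decay}
$\cN(\tau)\lesssim\tau^{-1}$ and $\int^\infty\cD\,d\tau<\infty$.
\end{proposition}

\begin{proof}
Let $T\le\tau\le2T$, and suppose $\eps=\sup_{[T,\tau]}\cN\le1$. Integrate Lemma
\ref{L:energy}, treating $\int\tau\cS$ by parts and Proposition \ref{P:sextic}.
This gives
\[
\tau\cE(\tau)+\int_T^\tau\cD\le T\cE(T)+CT(\eps^{1/6}+T^{-1})\eps .
\]
If $T$ is large and $\cN(T)$ is small, then \eqref{E:coercive} and a continuity
argument give $\sup_{[T,2T]}\cN\lesssim\cE(T)$. Hence
\begin{equation}\label{E:dyadic}
2T\cE(2T)+\int_T^{2T}\cD\le T\cE(T)\big(1+C\cE(T)^{1/6}+CT^{-1}\big).
\end{equation}
By \eqref{E:liminf}, there is such a $T$ for which the last factor is at most
$3/2$. By induction, $\cE(2^jT)\le(3/4)^j\cE(T)$. So the product of the factors in
\eqref{E:dyadic} over all the intervals $[2^jT,2^{j+1}T]$ converges, and
$\tau\cE$ is bounded. Summing \eqref{E:dyadic} then bounds $\int\cD$.
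\end{proof}

\section{Proof of Theorem \ref{T:ODE}}\label{S:ODE}

From now on norms refer to $dz$. Fix a real $\varrho\in C_c^\infty((-1,1))$ with
integral one, and put $\varrho_r=r^{-1}\varrho(\cdot/r)$.

\subsection{Reduction to a Schr\"odinger system}

\begin{lemma}\label{L:NLS}
There is a function $\beta(s,z)$, smooth in $z$, such that
\begin{gather}
\pt_s\beta+\tfrac i2e^{-s}\pt_z^2\beta=i\cF(\beta)+f,\label{E:NLS}\\
\|\beta-\alpha\|_2\lesssim e^{-s/4},\qquad\|\beta\|_2+\|\beta\|_4\lesssim1,\qquad
\|f\|_1+\|f\|_{6/5}\lesssim e^{-s/8}.\notag
\end{gather}
The function $K(s)=e^{-s}\|\pt_z\beta(s)\|_2^2$ is bounded and integrable.
\end{lemma}

\begin{proof}
Write $\alpha=\alpha^\sharp+\alpha^\flat$ with
$\alpha^\sharp=\frac12e^{-i\tau}\tau^{1/2}(u+i\phi)$ and
$\alpha^\flat=-\frac i2e^{-i\tau}\tau^{1/2}D\psi$. Proposition \ref{P:decay} gives
\[
\|\alpha^\sharp\|_2+\|\alpha^\sharp\|_4\lesssim1,\quad
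\|\alpha^\sharp\|_\infty\lesssim\tau^{1/6},\quad
\|\pt_z\alpha^\sharp\|_2\lesssim\tau^{1/2},\quad
\|\alpha^\flat\|_2\lesssim\tau^{-1/2}.
\]
The function $w$ obeys the same bounds as $\alpha^\sharp$. Let
$\Lambda=\tau^{3/4}$, let $P$ be convolution with $\varrho_{1/\Lambda}$, and put
$\tilde\alpha=P\alpha$. Then $\|\tilde\alpha\|_2+\|\tilde\alpha\|_4\lesssim1$,
$\|\tilde\alpha\|_\infty\lesssim\tau^{1/6}$, and
\begin{gather*}
\|\tilde\alpha-\alpha\|_2+\|(\pt_sP)\alpha\|_2\lesssim\tau^{-1/4},\qquad
\|\pt_z^{j+1}\tilde\alpha\|_2\lesssim\Lambda^j\tau^{1/2},\\
\tau^{-1}\|\pt_z\tilde\alpha\|_2^2\lesssim\tau\cD+\tau^{-1/2}.
\end{gather*}
The last bound uses the boundedness of $PG^{-1/2}$. Apply $P$ to the equation
\[
2i\pt_s\alpha=e^{-i\tau}\big(\tau^{-1}\pt_z^2w-F(w)-\tfrac1{4\tau}w\big).
\]
Since $\|F(w)\|_2\lesssim\tau^{1/6}$, we first get
$\|\pt_z^j\pt_s\tilde\alpha\|_2\lesssim\Lambda^j\tau^{1/4}$. The commutator
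\[
PF(w)-F(Pw)=P(F(w)-F(Pw))+(P-1)F(Pw)
\]
is $O(\tau^{-1/4})$ in $L^1$ and $O(\tau^{1/12})$ in $L^2$. Hence it is
$O(\tau^{-5/36})$ in $L^{6/5}$, and it can be put into $f$. All functions are
supported in $|z|\le s+1$, so every term which is $O(\tau^{-1/4})$ in $L^2$ can be
put into $f$ as well. Up to such terms, $Pw=2\Re(e^{i\tau}\tilde\alpha)$ yields
\[
\pt_s\tilde\alpha+\tfrac i2e^{-s}\pt_z^2\tilde\alpha
=i\cF(\tilde\alpha)+\sum_{k=2,-2,-4}e^{ik\tau}g_k .
\]
Here $g_k$ is cubic in $\tilde\alpha$ and $\ol{\tilde\alpha}$, except that $g_{-2}$
also contains $-\frac i{2\tau}\pt_z^2\ol{\tilde\alpha}$. The bounds above give
$\|\pt_z^jg_k\|_2\lesssim\Lambda^j\tau^{1/4}$ for $j\le2$, and
$\|\pt_sg_k\|_2\lesssim\tau^{3/4}$. Define
\[
\beta=\tilde\alpha-\sum_k\frac{e^{ik\tau}}{ik\tau}g_k .
\]
Then $\|\pt_z^j(\beta-\tilde\alpha)\|_2\lesssim\Lambda^j\tau^{-3/4}$ and
$\|\beta-\tilde\alpha\|_\infty\lesssim\tau^{-3/8}$. The oscillating terms cancel.
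The new errors, namely $\pt_s(g_k/\tau)$, $\tau^{-2}\pt_z^2g_k$ and
$\cF(\beta)-\cF(\tilde\alpha)$, are $O(\tau^{-1/4})$ in $L^2$. Finally
$K\lesssim\tau\cD+\tau^{-1/2}$, and Proposition \ref{P:decay} applies.
\end{proof}

\subsection{Transport of first integrals}

\begin{lemma}\label{L:transport}
Let $J(s,a)$ be smooth on $[s_1,s_2]\times\C^N$ and constant along solutions of
\eqref{E:ODE}. Suppose $J(s,0)=0$ and $|d_aJ|+|d_a^2J|\le1$. Then
\[
\|J(s_2,\beta(s_2))-J(s_1,\beta(s_1))\|_{L^1+L^2}\to0\quad\text{as }s_1\to\infty,
\]
uniformly in $s_2\ge s_1$ and in $J$.
\end{lemma}

\begin{proof}
Let $j=J(s,\beta)$ and $r=e^{-s/2}$. By \eqref{E:NLS}, $\pt_sj=r\pt_zg+k$, where
\[
g=-\tfrac12d_aJ(ir\pt_z\beta),\qquad
k=\tfrac12d_a^2J(r\pt_z\beta,ir\pt_z\beta)+d_aJ(f).
\]
Thus $\|g\|_2^2+\|r\pt_zj\|_2^2\lesssim K$ and $\|k\|_1\lesssim K+e^{-s/8}$. For
$0<\eta<1$ put $Q_s=\exp(\eta r^2\pt_z^2)$. Then
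$\|j-Q_sj\|_2\lesssim\eta^{1/2}$ and
\[
\pt_s(Q_sj)=r\pt_zQ_s(g-\eta r\pt_zj)+Q_sk .
\]
We have $\int r^2\xi^2e^{-2\eta r^2\xi^2}ds\le(2\eta)^{-1}$ for all $\xi$. By
Plancherel's theorem and the Cauchy-Schwarz inequality in $s$, the integral of
the first term has $L^2$ norm $\lesssim(\eta^{-1}\int_{s_1}^\infty K)^{1/2}$. The
integral of the second term tends to zero in $L^1$. Let $s_1\to\infty$ and then
$\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ODE}]
Let $\chi_R$ be a smooth radial cutoff on $\C^N$, equal to one for $|a|\le R$.
The set $\{|\beta(s)|>R\}$ has measure $O(R^{-4})$. Apply Lemma \ref{L:transport}
to a multiple of $\chi_R\cI$, and let $R\to\infty$. It follows that
$\cI(\beta(s))$, and hence $\cI(\alpha(s))$, converges in measure. The limit takes
values in $\cI(\C^N)$, which is closed because $\cI$ is proper.

The family $|\beta(s)|^2$ is bounded in $L^2$. By \eqref{E:flux} and Theorem
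\ref{T:decay},
$\limsup_{s\to\infty}\|\alpha(s)\|_{L^2(|z|>R)}\lesssim e^{-R/2}$. Hence
$|\alpha(s)|^2$ converges in $L^1$, which proves (2).

Next apply the lemma on $[s,s+\sigma]$ to a multiple of
$J(s',a)=\chi_R(a)\Phi_{s+\sigma-s'}(a)$. This shows that
$\alpha(s+\sigma)-\Phi_\sigma(\alpha(s))\to0$ in measure, uniformly for
$\sigma\le S$. Since $\Phi_\sigma$ preserves the modulus and $|\alpha|^2$ converges
in $L^1$, the convergence holds in $L^2$.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:main}

Put $\lambda_0=1/200$. For an integer $k\ge1$, let $\mathcal O$ be the set of
$\iota\in\R^2$ with $|\iota|<k$ such that $\|d\Phi_k\|<e^{\lambda_0k}$ on
$\cI^{-1}(\iota)$. It is open because $\cI$ is proper. The set
$\cU=\cI^{-1}(\mathcal O)$ is open, bounded and invariant. A symplectic matrix
has the same norm as its inverse, so
\begin{equation}\label{E:Lyap}
\|d\Phi_s(a)\|\le Ce^{\lambda_0|s|}\qquad(a\in\cU,\ s\in\R).
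\end{equation}
The set $\cZ$ is a countable union of sets of the form
\[
E=\{z\ |\ \dist(\cI_+(z),\mathcal O^c)\ge3\nu\},\qquad\nu>0 .
\]
We fix $k$ and $\nu$ and work on $E$. In this section $L\ge1$ is the length of a
time step. Constants $C$ do not depend on $L$, while constants $C_L$ may.

\subsection{The linearized equation}
Let $\cL=\pt_\sigma+\frac i2e^{-\sigma}\pt_y^2$ on $[0,L]\times\R$, and put
\[
\mathsf S=L^\infty_\sigma L^2_y\cap L^4_\sigma L^\infty_y,\qquad
\mathsf S'=L^1_\sigma L^2_y+L^{6/5}_{\sigma,y}.
\]
After the change of time $\sigma\mapsto e^{-\sigma}$, the Strichartz estimates
\cite{Caz} give $\|v\|_{\mathsf S}\le C_L(\|v(0)\|_2+\|\cL v\|_{\mathsf S'})$.
Subtracting the solution of the free inhomogeneous equation and using Gronwall's
inequality, we deduce that
\begin{equation}\label{E:Str}
\|\cL v-g\|_2\le p(\sigma)\|v\|_2\quad\Longrightarrow\quad
\|v\|_{\mathsf S}\le C(L,\|p\|_{L^1})\big(\|v(0)\|_2+\|g\|_{\mathsf S'}\big).
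\end{equation}

The next lemma says that dispersion does not increase the exponent in
\eqref{E:Lyap}, whatever the size of the background.

\begin{lemma}\label{L:linear}
Let $b:\R\to\cU$ satisfy $|b'|+|b''|\le\eta$, and put $A=\Phi_\sigma(b)$. If $\eta$
is small depending on $L$, then every solution to $\cL v=i\,d\cF(A)v$ satisfies
\[
\|v(L)\|_2\le CLe^{\lambda_0L}\|v(0)\|_2 .
\]
\end{lemma}

\begin{proof}
We have $d\cF(A)v=\mathcal Av+\mathcal B\bar v$, where
$\mathcal A=3\T(A,\bar A,\cdot)$ is real symmetric and
$\mathcal B=\frac32\T(A,A,\cdot)$. The matrices $\mathcal A$, $\mathcal B$,
$\pt_\sigma\mathcal B$ are bounded by $C$. The first two $y$-derivatives of
$\mathcal A$ and $\mathcal B$ are bounded by $C_L\eta$. Normalize $\|v(0)\|_2=1$,
so that $\|v\|_2\le C_L$.

Let $K_0$ be a large constant, and let $J\le CL$ be the least integer with
$4^Je^{-L}\ge K_0$. Take a Littlewood-Paley decomposition $v=\sum_{j=0}^Jv_j$
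with real even symbols, where $v_j$ has frequencies $|\xi|\le2^{j+1}$ if $j<J$
and $|\xi|\ge2^{j-1}$ if $j>0$. Each $v_j$ solves the same equation, up to a
commutator of norm at most $C_L\eta$.

As long as $4^je^{-\sigma}\ge K_0$, put
$\tilde v=v_j-e^\sigma\mathcal B\,\pt_y^{-2}\bar v_j$, so that
$\|\tilde v\|_2\sim\|v_j\|_2$. The identity
$\cL\bar v_j=\ol{\cL v_j}+ie^{-\sigma}\pt_y^2\bar v_j$ gives
\[
\|\cL\tilde v-i\mathcal A\tilde v\|_2\le Ce^\sigma4^{-j}\|v_j\|_2+C_L\eta .
\]
The matrix $\mathcal A$ is symmetric, and the integral of $e^\sigma4^{-j}$ over
these times is at most $1/K_0$. So $\|v_j\|_2\le C+C_L\eta$ there.

If any times remain, then $j<J$ and
$\|e^{-\sigma}\pt_y^2v_j\|_2\le4^{j+1}e^{-\sigma}\|v_j\|_2$. The integral of this
coefficient over the remaining times is at most $4K_0$. We use Duhamel's formula
for the pointwise propagator $d\Phi_{\sigma-\sigma'}(A(\sigma',y))$. By
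\eqref{E:Lyap} and Gronwall's inequality,
$\|v_j(L)\|_2\le Ce^{\lambda_0L}+C_L\eta$. Sum over $j$.
\end{proof}

\subsection{One time step}
Fix a time $s_*$, and use the variables $\sigma=s-s_*$ and $y=e^{s_*/2}z$. Then
\eqref{E:NLS} becomes $\cL\beta=i\cF(\beta)+f$. In this subsection norms refer to
$dy$. Write $\delta_hg=g(\cdot+h)-g$ and $b=\varrho*\beta(0)$. For an interval $I$
of length $R$, with concentric dilates $nI$, define
\begin{gather*}
\mathsf o^2=\int_{-1}^1\|\delta_h\beta(0)\|_{L^2(5I)}^2dh,\qquad
\mathsf e^2=\frac1R\|\pt_y\beta\|_{L^2([0,L]\times5I)}^2,\\
\mathsf f=\|f\|_{L^{6/5}([0,L]\times5I)} .
\end{gather*}

\begin{lemma}\label{L:step}
There are $\eps_L>0$ and $R_L$ with the following property. Suppose $R\ge R_L$,
$b(5I)\subset\cU$, and
\begin{equation}\label{E:good}
\mathsf o\le R^{-1/8},\qquad\mathsf f\le R^{-1/8},\qquad\mathsf e\le\eps_L .
\end{equation}
Then, for $0\le\sigma\le L$ and $|h|\le1$,
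\begin{gather}
\|\beta(\sigma)-\Phi_\sigma(b)\|_{L^2(2I)}+\|b'\|_{L^\infty(2I)}\le C_LR^{-1/8},
\label{E:step1}\\
\|\delta_h\beta(L)\|_{L^2(I)}\le CLe^{\lambda_0L}\|\delta_h\beta(0)\|_{L^2(5I)}
+C_L(R^{-1/2}\mathsf e+\mathsf f).\label{E:step2}
\end{gather}
\end{lemma}

\begin{proof}
On $5I$ we have $\|\beta(0)-b\|_2+\|b'\|_{H^2}\le C\mathsf o$. Put
$A=\Phi_\sigma(b)$ and $v=\beta-A$. Then
$\|\pt_yA\|_{H^1(5I)}\le C_L\mathsf o$ and
\[
|\cL v-f|\le C(1+|v|^2)|v|+|\pt_y^2A|\quad\text{on }5I .
\]

We first cut off where the energy is small. Each of the two components of
$5I\setminus4I$ contains a unit interval $J_\pm$ with
$\|\pt_y\beta\|_{L^2([0,L]\times J_\pm)}\le C\mathsf e$. Let
$p(\sigma)=\|\pt_yv\|_{L^2(J_+\cup J_-)}$, so that
$\|p\|_{L^2}\le C_L(\mathsf e+\mathsf o)$. Let $\chi$ equal one between $J_-$ and
$J_+$, and decrease to zero across them with a fixed profile. Then
$\|v\|_{L^\infty(J_\pm)}\le C(\|\chi v\|_{L^2(J_\pm)}+p)$, and so
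\[
\|\cL(\chi v)-\chi f\|_2\le C(1+\|\chi v\|_\infty^2+p^2)\|\chi v\|_2+Cp+C_L\mathsf o .
\]
By \eqref{E:Str} and a continuity argument,
\begin{equation}\label{E:rough}
\|v\|_{\mathsf S([0,L]\times4I)}\le\theta:=C_L(\eps_L+R^{-1/8}).
\end{equation}
We can make $\theta$ as small as we wish, depending on $L$.

Now let $\chi$ instead be supported in $3I$ and equal to one on $2I$, with
$|\chi^{(j)}|\le CR^{-j}$. Then $[\cL,\chi]v$ has norm at most $C_LR^{-1/2}$ in
$L^1L^2$. By \eqref{E:rough}, we may apply \eqref{E:Str} to $\chi v$. This gives
\eqref{E:step1}.

Finally, $\tilde v=\chi\delta_h\beta$ satisfies
$|\cL\tilde v-i\,d\cF(A)\tilde v-g|\le\tilde p(\sigma)|\tilde v|$, where
\[
g=\chi\delta_hf+[\cL,\chi]\delta_h\beta,\qquad
\|g\|_{\mathsf S'}\le C_L(R^{-1/2}\mathsf e+\mathsf f),\qquad
\|\tilde p\|_{L^1}\le C_L\theta .
\]
The last bound follows from \eqref{E:rough}. Replace $b$ by $b\circ\pi$, where
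$\pi:\R\to4I$ has bounded derivatives and is the identity on $3I$. This does not
change $A$ on the support of $\tilde v$. By \eqref{E:Str}, $\tilde v$ differs from
the solution in Lemma \ref{L:linear} with the same initial value by at most
$C_L(\theta\|\tilde v(0)\|_2+\|g\|_{\mathsf S'})$. This proves \eqref{E:step2}.
\end{proof}

\subsection{Removal of bad rays}
We return to the variable $z$. We choose, in this order, a large $L$, a large
$R_0$, and a large $s_0$ for which $K(s_0)$ is small. The last choice is possible
because $K$ is integrable. Put
\[
s_n=s_0+nL,\quad r_n=e^{-s_n/2},\quad R_n=R_0e^{nL/20},\quad\ell_n=R_nr_n,\quad
b_n=\varrho_{r_n}*\beta(s_n).
\]
We require $\ell_{n+1}\le\ell_n/2$, $K(s_0)\le R_0^{-2}$ and
$e^{-3s_0/20}\le R_0^{-2}$. Then $e^{-3s_n/20}\le R_n^{-2}$ for all $n$.

Let $\Omega_0=\{z\ |\ \dist(\cI(b_0(z)),\mathcal O^c)>\nu\}$. Given $\Omega_n$,
partition $\R$ into intervals $I$ of length $\ell_n$, and consider those with
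$5I\subset\Omega_n$. Call such an interval \emph{good} if \eqref{E:good} holds
with $s_*=s_n$ and $R=R_n$, and \emph{bad} otherwise. Let $\Omega_{n+1}$ be the
union of the good intervals, and $\mathcal B_n$ the union of the bad ones.

If $b_n(\Omega_n)\subset\cU$, then \eqref{E:step1} gives
\begin{equation}\label{E:pseudo}
|b_{n+1}-\Phi_L(b_n)|\le C_LR_n^{-1/8}\quad\text{on }\Omega_{n+1}.
\end{equation}
For large $R_0$ the sum of these errors is small. By induction,
$\dist(\cI(b_n),\mathcal O^c)\ge\nu/2$ on $\Omega_n$ for all $n$. So Lemma
\ref{L:step} applies to every good interval.

\begin{lemma}\label{L:holder}
$X_n(h):=\|\delta_h\beta(s_n)\|_{L^2(\Omega_n)}\le C_LR_n^{-3/4}$ for
$|h|\le r_n$.
\end{lemma}

\begin{proof}
Summing over all intervals of the $n$-th partition, we have
\begin{equation}\label{E:sums}
\sum_I\ell_n\mathsf e^2\le C_L\int_{s_n}^{s_{n+1}}K\,ds,\qquad
\sum_Ir_n\mathsf f^{6/5}\le C_Le^{-3s_n/20}\le C_LR_n^{-2}.
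\end{equation}
Take the $\ell^2$ sum of \eqref{E:step2} over the good intervals. Since
$CLe^{\lambda_0L}\le e^{L/100}$ for large $L$, we get
\begin{equation}\label{E:rec}
X_{n+1}(h)\le e^{L/100}X_n(h)+C_LR_n^{-1}\qquad(|h|\le r_n).
\end{equation}
We also have $X_m(h)\le K(s_m)^{1/2}|h|/r_m$ for all $m$ and $h$.

Given $n$, let $m\le n$ be the largest index with $r_n/r_m\le R_m^{-1}$, or $m=0$
if there is none. In both cases $X_m(h)\le CR_m^{-1}$ for $|h|\le r_n$, and
$e^{(n-m)L/2}\le C_LR_m$. Iterating \eqref{E:rec} from $m$ to $n$, we obtain
\[
X_n(h)\le C_Le^{(n-m)L/100}R_m^{-1}\le C_LR_m^{-49/50}.
\]
Since $R_n=R_me^{(n-m)L/20}\le C_LR_m^{11/10}$, the lemma follows.
\end{proof}

\begin{lemma}\label{L:measure}
Let $\Omega_\infty=\bigcap_n\Omega_n$. The measure of $E\setminus\Omega_\infty$ can
be made arbitrarily small by the choice of $R_0$ and $s_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:holder}, the sum of $r_n\mathsf o^2$ over the intervals with
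$5I\subset\Omega_n$ is at most $C_LR_n^{-3/2}$. Chebyshev's inequality and
\eqref{E:sums} give
\[
|\mathcal B_n|\le\sum_{5I\subset\Omega_n}\ell_n
\big(R_n^{1/4}\mathsf o^2+R_n^{3/20}\mathsf f^{6/5}+\eps_L^{-2}\mathsf e^2\big)
\le C_L\Big(R_n^{-1/4}+\int_{s_n}^{s_{n+1}}K\Big).
\]
A point outside $\Omega_{n+1}$ lies in $\mathcal B_n$ or within $3\ell_n$ of
$\Omega_n^c$. Hence a point outside $\Omega_\infty$ lies within $6\ell_n$ of some
$\mathcal B_n$, or within $6\ell_0$ of $\Omega_0^c$. The points of the first kind
have measure at most
\[
13\sum_n|\mathcal B_n|\le C_L\Big(R_0^{-1/4}+\int_{s_0}^\infty K\Big).
\]

For the second kind, fix $R_0$ and let $s_0\to\infty$ with $K(s_0)\to0$. Then
$\|b_0-\beta(s_0)\|_2\to0$, so $\cI(b_0)\to\cI_+$ in measure. The oscillation of
$b_0$ on $[z-7\ell_0,z+7\ell_0]$ has $L^2_z$ norm at most $CR_0K(s_0)^{1/2}$, which
tends to zero. So the measure of the set of $z\in E$ within $6\ell_0$ of
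$\Omega_0^c$ tends to zero.
\end{proof}

\subsection{Construction of the final state}
The set $\{a\ |\ \dist(\cI(a),\mathcal O^c)\ge\nu/2\}$ is a compact invariant
subset of $\cU$. By \eqref{E:Lyap}, $\Phi_s$ is Lipschitz on it with constant
$Ce^{\lambda_0|s|}$. From here on, constants may also depend on $L$, $R_0$ and
$s_0$. Thus $R_n^{-1/8}\sim e^{-s_n/160}$. Since $\lambda_0<1/160$,
\eqref{E:pseudo} shows that
\[
a(z)=\lim_{n\to\infty}\Phi_{-s_n}(b_n(z))
\]
exists for $z\in\Omega_\infty$, and that
\[
|\Phi_{s_n}(a)-b_n|\lesssim\sum_{j\ge n}e^{\lambda_0(s_j-s_n)}R_j^{-1/8}
\lesssim e^{-s_n/160}.
\]
Combine this with \eqref{E:step1} and Lemma \ref{L:NLS}. For every bounded
interval $J$ we get
\begin{equation}\label{E:rate}
\|\alpha(s)-\Phi_s(a)\|_{L^2(\Omega_\infty\cap J)}\lesssim_Je^{-s/160}.
\end{equation}
Hence $\cI(a)=\cI_+$ and \eqref{E:ray} hold almost everywhere on $\Omega_\infty$.

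If $z\in E$ and both $a$ and $a'$ have these two properties, then
$|\Phi_s(a)-\Phi_s(a')|=o(e^{-s/200})$ along a sequence $s\to\infty$. Applying
$\Phi_{-s}$ gives $a=a'$. So $a(z)$ is unique and does not depend on the choices
made above. By Lemma \ref{L:measure}, it is defined almost everywhere on $E$, and
hence on $\cZ$.

By \eqref{E:rate}, $\alpha(s)-\Phi_s(a)\to0$ locally in measure on $\cZ$. By
Theorem \ref{T:ODE}, $|\alpha(s)|^2\to|a|^2=|\Phi_s(a)|^2$ in $L^1(\cZ)$.
Therefore $a\in L^2(\cZ)$ and the convergence holds in $L^2(\cZ)$.\qed

\section{Proofs of Corollaries \ref{C:ON} and \ref{C:two}}\label{S:cor}

\begin{proof}[Proof of Corollary \ref{C:ON}]
For $V=|u|^4/4$ we have
\[
2\cF(a)=2|a|^2a+(a\cdot a)\bar a=(3|a|^2+\mathcal J(a))a,\qquad
\mathcal J(a)=\bar a\,{}^ta-a\,{}^t\bar a .
\]
The matrix $\mathcal J(a)$ is imaginary and antisymmetric. So
$e^{is\mathcal J(a)/2}$ is a real rotation which commutes with $\mathcal J(a)$,
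and applying it to $a$ does not change $\mathcal J(a)$. Multiplying $a$ by a phase
does not change $\mathcal J(a)$ either. Thus
$\Phi_s(a)=\exp(\frac{is}2(3|a|^2+\mathcal J(a)))a$. The exponential is unitary,
so $\|d\Phi_s(a)\|\le1+C|s||a|^2$ and $\lambda\equiv0$. Apply Theorem
\ref{T:main} and \eqref{E:alpha}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:two}]
Clearly $\lambda(0,0)=0$. Let $|a|^2=\rho>0$. The map $d\Phi_s$ preserves the
flag $\R ia\subset a^\perp\subset\C^2$, where $a^\perp$ is the real orthogonal
complement. It acts isometrically on the first and last quotients. On the middle
quotient it acts as the derivative of the reduced flow on $\C P^1$, which is
Hamiltonian with respect to a multiple of $H(a)/|a|^4$. The variational equation
is thus block triangular with bounded coefficients. So $\lambda(\rho,h)=0$
whenever the reduced flow has growth rate zero on the corresponding level set.

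For a $C^1$ flow on a compact invariant set, the uniform growth rate of the
derivative is the supremum of the top Lyapunov exponents of the ergodic measures
\cite{Sch}. By Poincar\'e recurrence and the Poincar\'e-Bendixson theorem, an
ergodic measure on the sphere is carried by an equilibrium or a periodic orbit.
Since the flow preserves area, the exponents vanish except at equilibria whose
Hessian has negative determinant. This proves the first two assertions.

Let $V=\frac14(u_1^2+\kappa u_2^2)^2$ and
$a=(\sqrt x,e^{i\theta}\sqrt{1-x})$ with $0\le x\le1$. Then
\[
H=x^2+\kappa^2(1-x)^2+\tfrac23\kappa(2+\cos2\theta)\,x(1-x).
\]
The derivative $\pt_xH$ is affine in $x$. If $0<\kappa<1/3$, it is positive at
$x=0$ and at $x=1$. So the only critical points are the two poles, and they are
nondegenerate extrema. This property persists under small perturbations of $V$.
\end{proof}

\end{document}
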